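# Screening operators of the corner vertex algebras and plane partitions with a pit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the corner vertex algebra $Y_{N_1,N_2,N_3}$ equals the joint kernel of the screening operators of its free field realization. The realization depends on an ordering of $N_1+N_2+N_3$ free bosons of three colours. At every irrational coupling, we prove the conjectured equality when at most two colours occur. For three colours it holds for some orderings and fails for others, including the standard one, and we give the exact criterion. Where it fails, one further operator restores it.

## 1. Introduction

A free field realization embeds an infinite-dimensional symmetry algebra in a Fock space. The Fock space is usually too large, and one tries to cut out the image as the joint kernel of screening operators. For principal $W$-algebras at generic level this is a theorem of Feigin and Frenkel [FF].

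In models with supersymmetry some screening operators are fermionic: they are zero modes $\eta_0$ of $\eta$–$\xi$ systems [FMS]. Yang and Zhang [YZ], following [KSU], studied the kernel of $\eta_0$ as a module over a quantum affine superalgebra that commutes with it. They computed its character by a BRST resolution and used the result to correct a conjecture on the submodules of the Fock space.

Bosonic and fermionic screening operators occur together in the corner vertex algebras $Y_{N_1,N_2,N_3}$ of Gaiotto and Rapčák [GR]. We take these algebras in the form given in [PR1], as truncations of $W_{1+\infty}$ whose vacuum characters count plane partitions with a pit. Procházka and Rapčák [PR2], extending Bershtein–Feigin–Merzon [BFM] and Litvinov–Spodyneiko [LS], proposed the following description. Arrange $N_a$ bosons of colour $a$, for $a=1,2,3$, in any order, and attach a screening operator to each adjacent pair. The joint kernel should be $Y_{N_1,N_2,N_3}$. This kernel serves as the definition in the geometric works [RSYZ, Bu], and the proposal is used in [CH].

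For one colour the statement follows from [FF, SV, MO]. For $(N_1,N_2,N_3)=(n,1,0)$ it follows from work on subregular $W$-algebras [FS, CGN, CL]. The inclusion of the corner algebra in the kernel is known in general [BFM, RSYZ]. As far as we know, the opposite inclusion has been open even for two colours.

In this paper we decide the question for all orderings. As in [YZ], we regard the kernel as a module over a quantum algebra commuting with the screening operators, here the affine Yangian of $\mathfrak{gl}_1$. In section 3 we describe the submodule generated by the vacuum and the singular vectors modulo it. In section 4 we prove the conjecture for two colours. In section 5 we treat three colours. There the resolution of [YZ] gives a first counterexample, Theorem 4 gives the exact criterion, and Theorem 5 gives a corrected statement valid for every ordering. Three technical arguments are placed in appendices. We do not treat the $q$-deformed algebras of [BFM, HMNW].

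## 2. Preliminaries

### 2.1 The affine Yangian and its MacMahon modules

Fix nonzero complex numbers $h_1,h_2,h_3$ with $h_1+h_2+h_3=0$ and $h_1/h_2\notin\mathbb Q$. Put
$$\sigma=h_1h_2h_3,\qquad \varphi(u)=\prod_{a=1}^3\frac{u+h_a}{u-h_a}.$$
Points of $\mathbb Z^3$ are called *boxes*, and $\epsilon_1,\epsilon_2,\epsilon_3$ are the unit vectors. Let $h(p)=\sum_a p_ah_a$. Then $h(p)=h(p')$ exactly when $p-p'\in\mathbb Z(1,1,1)$, in which case we say that $p$ and $p'$ lie on the same *diagonal*.

A *plane partition with origin $o$* is a finite order ideal of $o+\mathbb Z_{\ge0}^3$. The *weight* of a finite set $\tau$ of boxes is the multiset of their diagonals. The function $\prod_{p\in\tau}\varphi(u-h(p))$ determines the weight, because the divisor of $\varphi$ is a nonzero element of the group ring of $(\mathbb C,+)$, which is a domain.

The affine Yangian $\mathcal Y$ has generators $e_k,f_k,\psi_k$ $(k\ge0)$. They satisfy $[\psi_j,\psi_k]=0$ and $[e_j,f_k]=\psi_{j+k}$, together with the exchange and Serre relations of [Ts]. Set
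$$e(u)=\sum e_ku^{-k-1},\qquad f(u)=\sum f_ku^{-k-1},\qquad \psi(u)=1+\sigma\sum\psi_ku^{-k-1}.$$
The degree operator $D$ and the operator $H$ are $\psi_2/2$ and $(\psi_3-\sigma\psi_0\psi_2)/6$, shifted by constants so as to kill the vacuum. The $e_k$ have degree $1$, the $f_k$ have degree $-1$, and
$$[H,e_k]=e_{k+1},\qquad [H,f_k]=-f_{k+1}.\tag{2.1}$$
There is a Heisenberg subalgebra $[J_m,J_n]=m\psi_0\delta_{m+n,0}$ with $J_{-1}=e_0$, $J_1=-f_0$, and $nJ_{-n-1}=[e_1,J_{-n}]$ for $n>0$. So a graded subspace of a module is a submodule if and only if it is stable under $H$ and all $J_n$.

A nonzero homogeneous vector is *singular* if all $f_k$ kill it. By the triangular decomposition of $\mathcal Y$, this means that it has the lowest degree in the submodule it generates. The singular vectors span a $\psi(u)$-stable subspace. A module generated by a singular eigenvector of $\psi(u)$ has a unique simple quotient, which depends only on the eigenvalue.

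We use the following known results. See [SV, Pr, RSYZ] for (i) and (iii), and [Pr] for (ii), which is the Yangian form of [FJMM].

**Theorem 1.**

*(i) Tensor products of modules with degrees bounded below are modules. The operators $D$ and $J_n$ act additively, and*
$$H=H\otimes1+1\otimes H+\sigma\sum_{n>0}nJ_n\otimes J_{-n}.\tag{2.2}$$

*(ii) For $t\in\mathbb C$ there is a module $M_o(t)$ whose basis is the set of plane partitions $\pi$ with origin $o$. The operators $D$, $H$ and $\psi(u)$ are diagonal, with eigenvalues $|\pi|$, $\sum_{p\in\pi}h(p)$ and*
$$\psi_\pi(u)=\frac{u-t}{u-h(o)}\prod_{p\in\pi}\varphi(u-h(p)).$$
*In a suitable normalization,*
$$e(u)\pi=\sum_{p\ \mathrm{addable}}\frac{\alpha_{\pi,p}}{u-h(p)}(\pi+p),\qquad f(u)\pi=\sum_{p\ \mathrm{removable}}\frac{\beta_{\pi,p}\,(h(p)-t)}{u-h(p)}(\pi-p),$$
*where $\alpha_{\pi,p}$ and $\beta_{\pi,p}$ are nonzero and independent of $t$. For $N\ge o$, the plane partitions containing the box $N$ therefore span a submodule of $M_o(h(N))$. We denote the quotient by $M[o,N]$.*

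*(iii) $M[o,o+\epsilon_a]$ is the Fock space of the $J_n$ at level $g=-h_a/\sigma$. On it,*
$$H=C+\frac\sigma2\sum_{n>0}(n-1)J_{-n}J_n+h(o)D,\qquad C=\frac1{2g^2}\sum_{m,n>0}\bigl(J_{-m-n}J_mJ_n+J_{-m}J_{-n}J_{m+n}\bigr).$$

The module $M[0,N]$ is the vacuum module of $Y_{N_1,N_2,N_3}$, and the excluded box $N$ is the *pit*. If $N-o$ has a zero coordinate, no box occurring in $M[o,N]$ lies on the diagonal of $N$. All coefficients of $f(u)$ in $M[o,N]$ are then nonzero.

For a rectangular block $\pi$ with origin $o$ and edge vectors $v_1,v_2,v_3$, the product in (ii) telescopes:
$$\psi_\pi(u)=\frac{(u-t)\prod_{i<j}\bigl(u-h(o+v_i+v_j)\bigr)}{\bigl(u-h(o+v_1+v_2+v_3)\bigr)\prod_i\bigl(u-h(o+v_i)\bigr)}.\tag{2.3}$$

### 2.2 Bosonization

Let $\kappa=\kappa_1\cdots\kappa_r$ be a word in the colours $1,2,3$. A *factor* of $\kappa$ is a string of consecutive letters. Put $p_0=0$, $p_i=p_{i-1}+\epsilon_{\kappa_i}$ and $N=p_r$. Define
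$$F_\kappa=F_1\otimes\cdots\otimes F_r,\qquad F_i=M[p_{i-1},p_i],\qquad Y_\kappa=\mathcal Y|0\rangle\subset F_\kappa .$$
Thus $Y_\kappa$ is the image of $W_{1+\infty}$ in the algebra of $r$ free bosons. We use the same notation for factors of $\kappa$. Moving the origin only adds a multiple of $D$ to $H$, so it does not affect submodules.

Write $J^i_n,g_i,D_i,C_i$ for the data of $F_i$, and $J_n=\sum_iJ_n^i$. By Theorem 1,
$$H=W+\frac\sigma2\sum_{n>0}nJ_{-n}J_n+\frac{h(N)}2D,\tag{2.4}$$
where
$$W=\sum_iC_i+\frac\sigma2\sum_{i<j}\sum_{n>0}n\bigl(J^j_{-n}J^i_n-J^i_{-n}J^j_n\bigr)+\frac12\sum_ih(p_{i-1}+p_i-N)D_i .\tag{2.5}$$

### 2.3 Screening operators

For $1\le i<r$, choose a colour $c$ different from $\kappa_i$ and $\kappa_{i+1}$, and set
$$A^i_n=\frac1{h_c}\Bigl(\frac{J^i_n}{g_i}-\frac{J^{i+1}_n}{g_{i+1}}\Bigr),\qquad S_i=\operatorname{Res}_\zeta\ \exp\Bigl(\sum_{n>0}\frac{A^i_{-n}\zeta^n}n\Bigr)\exp\Bigl(-\sum_{n>0}\frac{A^i_n\zeta^{-n}}n\Bigr).$$
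The joint kernel is
$$K_\kappa=\bigcap_{i=1}^{r-1}\operatorname{Ker}S_i\subset F_\kappa .$$
If $\kappa_i=\kappa_{i+1}$, there are two choices of $c$, and Theorem 3 will show that they give the same kernel. If $\kappa_i\ne\kappa_{i+1}$, the boson $A^i$ has level $1$, and $S_i$ is the mode $\eta_0$ of the associated $\eta$–$\xi$ system, restricted to charge zero.

**Proposition 1** ([BFM, MO, RSYZ]). *Each $\operatorname{Ker}S_i$ is a submodule. Hence $Y_\kappa\subset K_\kappa$.*

Appendix A verifies this in our conventions. The conjecture asserts that $K_\kappa=Y_\kappa$.

## 3. The vacuum submodule of the Fock space

### 3.1 Leading components and characters

**Lemma 1.** *On a tensor product of two modules,*
$$f(u)=1\otimes f(u)+f(u)\otimes\psi(u)+\cdots,\qquad \psi(u)=\psi(u)\otimes\psi(u)+\cdots .$$
*The omitted terms lower the degree of the first factor by at least two and at least one, respectively.*

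*Proof.* Grade operators by their degree in the first factor. By (2.2), $H$ has the component $H_0=H\otimes1+1\otimes H$ in degree $0$, the component $-\sigma f_0\otimes e_0$ in degree $-1$, and no positive components.

By (2.1), $f_k$ has no positive components, and its component of degree $0$ is $1\otimes f_k$. Its component $G_k$ of degree $-1$ satisfies $G_0=f_0\otimes1$ and $G_{k+1}=-[H_0,G_k]+\sigma f_0\otimes\psi_k$. Hence
$$G_k=f_k\otimes1+\sigma\sum_{i+j=k-1}f_i\otimes\psi_j .$$
This is the first formula. The second follows from $\psi_k=[e_0\otimes1+1\otimes e_0,f_k]$. ∎

The $i$-th *layer* is the quadrant $\Lambda_i=\{p:p\ge p_{i-1},\ p\not\ge p_i\}$. The layers partition the set of boxes $p\ge0$ with $p\not\ge N$. The product basis of $F_\kappa$ is indexed by *configurations*, that is, subsets of this set which meet each layer in a Young diagram. Every plane partition with pit $N$ is a configuration.

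Order the eigenvalues of $(D_1,\dots,D_r)$ lexicographically. The *leading component* of a vector is its component of highest multidegree. For a graded subspace $U$, let $\operatorname{gr}U$ be the span of the leading components of its homogeneous elements. It has the same character as $U$, and
$$\operatorname{gr}(U\cap U')\subset\operatorname{gr}U\cap\operatorname{gr}U',\qquad \operatorname{gr}(U\otimes U')=\operatorname{gr}U\otimes\operatorname{gr}U'.$$
The *$D_1$-leading component* is defined in the same way, using $D_1$ alone.

By Lemma 1, $\psi(u)$ is triangular on $F_\kappa$. Its diagonal entry at a configuration $\tau$ is $(1-h(N)/u)\prod_{p\in\tau}\varphi(u-h(p))$. So the generalized eigenspaces $U_\mu$ of a submodule $U$ are labelled by weights $\mu$, and $\operatorname{gr}(U_\mu)=(\operatorname{gr}U)_\mu$.

From now on $a,b,c$ denote the three colours in some order, and $(x,y,z)$ are the corresponding coordinates of a box. In the rest of this section $a=\kappa_1$.

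**Theorem 2.** *There is an isomorphism $M[0,N]\cong Y_\kappa$. The image of a plane partition has as leading component a nonzero multiple of the same set of boxes. In particular, $\operatorname{gr}Y_\kappa$ is spanned by the plane partitions with pit $N$.*

*Proof.* Let $V=F_1\otimes M_{\epsilon_a}(t)$. It has a basis of vectors $\lambda\otimes\pi$, where $\lambda$ lies in the plane $x=0$. By Lemma 2(i) of appendix B, the weight of any plane partition with origin $0$ has multiplicity one in $V$.

First let $t\notin h(\mathbb Z^3)$, so that $M_0(t)$ and $M_{\epsilon_a}(t)$ are simple. By Lemma 1, the submodule of $V$ generated by the vacuum maps onto $M_0(t)$. By multiplicity one, the kernel of this map contains no weight of a plane partition.

If the kernel were nonzero, it would contain a singular eigenvector. The $D_1$-leading component of this vector is killed by $1\otimes f(u)$, so it is a multiple of some $\lambda\otimes\emptyset$. But $\lambda$ is a plane partition, which is a contradiction.

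We thus obtain an embedding $\iota:M_0(t)\to V$. By multiplicity one,
$$\iota(\lambda\cup\pi)=\gamma_{\lambda,\pi}\,\lambda\otimes\pi+(\text{terms of lower }D_1\text{-degree}),\qquad\gamma_{\lambda,\pi}\ne0.\tag{3.1}$$

The matrices of $H$ and of $J_{-n}$ $(n>0)$ on $M_{\epsilon_a}(t)$ do not depend on $t$. By (2.1) and (2.2), neither do the matrices of the $e_k$ on $V$. The $e_k$ generate $M_0(t)$ from the vacuum, so $\iota$ does not depend on $t$. All other matrix elements are polynomial in $t$. Hence $\iota$ is a homomorphism satisfying (3.1) for every $t$.

Now put $t=h(N)$ and project to $F_1\otimes M[\epsilon_a,N]$. If $N\in\pi$, the weight of $\lambda\cup\pi$ does not occur in the target, so its image is zero. Otherwise (3.1) persists. This gives an embedding $M[0,N]\to F_1\otimes M[\epsilon_a,N]$, and the theorem follows by induction on $r$. ∎

Consequently, for any rearrangement $\tilde\kappa$ of $\kappa$ there is a unique module isomorphism $\theta:Y_\kappa\to Y_{\tilde\kappa}$ fixing the vacuum.

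### 3.2 Singular vectors

The next argument follows the usual method of locating singular vectors in tensor products of Yangian modules (cf. [CP]).

**Proposition 2.** *Let $\kappa=a\kappa'$, where $\kappa'$ uses at most two colours, and let $V=F_1\otimes M[\epsilon_a,N]$. The weight of a singular eigenvector of $V/Y_\kappa$ has multiplicity one in $V$. It is the weight of one of the following pairs $(\lambda,\pi)$:*

*(0) $\lambda=\emptyset$ and $\pi=\{(1,0,0)\}$;*

*(b) $\lambda=R$ and $\pi=\{(1,y,0):0\le y\le N_b-N_a+1\}$;*

*(c) $\lambda=R$ and $\pi=\{(1,0,z):0\le z\le N_c-N_a+1\}$.*

*Here $R=\{0\}\times[0,N_b-N_a]\times[0,N_c-N_a]$, and cases (b) and (c) require $N_a\le\min(N_b,N_c)$.*

*Proof.* All coefficients of $f(u)$ are nonzero in both factors of $V$. Lift the singular eigenvector to a vector $v$ in the corresponding generalized eigenspace of $V$. Its weight is not that of a plane partition, since those weight spaces lie in $Y_\kappa$. Let $v_0$ be its $D_1$-leading component, and let $\lambda\otimes\pi$ occur in $v_0$. There is then a box $(1,i,j)\in\pi$ with $(0,i,j)\notin\lambda$.

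We have $f(u)v\in Y_\kappa$. By Lemma 1 and (3.1), $(1\otimes f(u))v_0$ is a combination of plane partitions. For a removable box $p$ of $\pi$, the term $\lambda\otimes(\pi-p)/(u-h(p))$ cannot cancel. So $\lambda\cup(\pi-p)$ is a plane partition, which forces $p=(1,i,j)$. Hence
$$\pi=\{1\}\times[0,i]\times[0,j],$$
and $(0,i,j)$ is addable to $\lambda$.

Let $(\tilde\lambda,\tilde\pi)$ have the same weight. The diagonals of
$$(2,0,0),\qquad(1,i+1,0),\qquad(1,0,j+1)\tag{3.2}$$
are unoccupied, so $\tilde\pi\subset\pi$. Whenever the diagonal of a box of $\pi$ meets $\Lambda_1$, it meets $\lambda$. So no box of $\pi$ can be replaced by a box in $\Lambda_1$, and $(\tilde\lambda,\tilde\pi)=(\lambda,\pi)$. This proves multiplicity one, and we may take $v_0=\lambda\otimes\pi$.

Let $p$ be a removable box of $\lambda$. It is not on the diagonal of $(1,i,j)$, because $(0,i,j)$ is addable. It is not on the diagonals (3.2), because these miss $\Lambda_1$.

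The residue of $f(u)v$ at $u=h(p)$ is therefore an element of $Y_\kappa$ of $D_1$-degree less than $|\lambda|$. By (3.1), its coefficient at $(\lambda-p)\otimes\pi$ vanishes. By Lemma 1, this coefficient is the residue of
$$\beta\,\frac{\psi_\pi(u)}{u-h(p)}+\bigl(\text{coefficient of }\pi\text{ in }f(u)v'\bigr),$$
for some $\beta\ne0$ and some $v'\in M[\epsilon_a,N]$. The second term has poles only at the diagonals (3.2). By (2.3), $\psi_\pi$ is regular at $h(p)$. Hence $\psi_\pi(h(p))=0$.

By (2.3) again, $p$ lies on the diagonal of one of the boxes
$$N,\qquad(2,i+1,0),\qquad(2,0,j+1),\qquad(1,i+1,j+1).$$
The second and third diagonals miss $\Lambda_1$. The fourth meets it in $(0,i,j)\notin\lambda$. Thus $p=N-N_a(1,1,1)$, and $\lambda$ is $\emptyset$ or $R$. Listing the addable boxes of $\lambda$ gives the three cases. ∎

## 4. Screening kernels with two colours

### 4.1 Proof of the conjecture

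**Theorem 3.** *If $\kappa$ uses at most two colours, then $K_\kappa=Y_\kappa$.*

*Proof.* This is clear for $r=1$. Write $\kappa=a\kappa'$. By induction, $K_\kappa\subset F_1\otimes Y_{\kappa'}$. Since $N_a>0=\min(N_b,N_c)$, Proposition 2 shows that any singular vector of $K_\kappa/Y_\kappa$ has degree one.

In degree one, $S_i$ acts as $-A^i_1$. So the degree-one part of $K_\kappa$ is spanned by $J_{-1}|0\rangle$, which lies in $Y_\kappa$. The quotient has no singular vector and is therefore zero. ∎

**Corollary 1.** *Let $\kappa=a\kappa'$, where $\kappa'$ is a word in $b$ and $c$ which begins with $b$ and contains $c$. Up to a scalar, $K_\kappa/Y_\kappa$ has at most one singular vector. It is of type (b) and has degree $N_bN_c+N_b+1$.*

*Proof.* By Theorem 3, $K_\kappa\subset F_1\otimes Y_{\kappa'}$, so Proposition 2 applies with $N_a=1$. Also $K_\kappa\subset Y_{ab}\otimes F_3\otimes\cdots\otimes F_r$. So in every configuration occurring in $\operatorname{gr}K_\kappa$, the first two layers form a plane partition. This excludes cases (0) and (c), where $\pi\subset\Lambda_2$. ∎

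### 4.2 Operations on words

Let $\kappa^{\rm op}$ be the reversed word. Define $\rho:F_\kappa\to F_{\kappa^{\rm op}}$ by $J^i_n\mapsto-J^{r+1-i}_n$ and $|0\rangle\mapsto|0\rangle$. It sends $S_i$ to $S_{r-i}$. By (2.5),
$$\rho W=-W\rho .\tag{4.1}$$
By (2.4), $\rho$ takes submodules to submodules. So it preserves the spaces $K$ and $Y$, and the singular vectors of $K/Y$.

**Proposition 3.** *If the letter $a$ occurs in $\kappa'$, then*
$$(F_1\otimes Y_{\kappa'})\cap\operatorname{Ker}S_1=Y_{a\kappa'}.$$
*The analogous statement holds for $\kappa'a$.*

*Proof.* Call the left side $U$. It contains $Y_{a\kappa'}$.

Suppose first that $\kappa'$ begins with $a$, or with $ba$ for some $b\ne a$. By Theorem 3, $U$ lies in $Y_{aa}\otimes F_3\otimes\cdots$ or in $Y_{aba}\otimes F_4\otimes\cdots$. The layers of this initial factor contain all boxes with $x\le1$.

A configuration occurring in $\operatorname{gr}U$ is a plane partition on these layers. It is also a plane partition with origin $\epsilon_a$ on the region $x\ge1$. Hence it is a plane partition, and Theorem 2 gives $U=Y_{a\kappa'}$.

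In the remaining case $\kappa'=b\kappa''$, with $a$ occurring in $\kappa''$. Rearrange $\kappa''$ so that it begins with $a$. The map $1\otimes1\otimes\theta$ commutes with $S_1$ and preserves the submodules generated by the vacuum, so we are reduced to the first case.

The statement for $\kappa'a$ follows by applying $\rho$. ∎

Call an interchange of two distinct adjacent letters *admissible* if neither of the letters next to the pair has the third colour.

**Proposition 4.** *If $\tilde\kappa$ arises from $\kappa$ by an admissible interchange, there is a module isomorphism $K_\kappa\cong K_{\tilde\kappa}$ taking $Y_\kappa$ to $Y_{\tilde\kappa}$.*

*Proof.* Let the pair occupy positions $i$ and $i+1$. Let $w$ be the factor formed by the pair and its existing neighbours, and let $\tilde w$ be the corresponding factor of $\tilde\kappa$. Apply $\theta:Y_{\kappa_i\kappa_{i+1}}\to Y_{\kappa_{i+1}\kappa_i}$ in these two positions. It takes $Y_w$ to $Y_{\tilde w}$, and by Theorem 3 these spaces are $K_w$ and $K_{\tilde w}$. The screening operators not belonging to $w$ act on other tensor factors, so they commute with $\theta$. ∎

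## 5. Screening kernels with three colours

A *turn* of $\kappa$ is a factor $ab^kc$ with $k\ge1$ and $a,b,c$ distinct. Its *sign* is the sign of the permutation $(a,b,c)$. A word has a turn exactly when it uses all three colours.

### 5.1 The word $123$

Here both screening operators are fermionic. As in [YZ], the charge sectors of an $\eta$–$\xi$ system form an exact sequence
$$0\to\operatorname{Ker}\eta_0\to F^{(0)}\xrightarrow{\eta_0}F^{(1)}\xrightarrow{\eta_0}F^{(2)}\to\cdots,$$
in which $F^{(l)}$ starts in degree $l(l+1)/2$. Hence
$$\operatorname{ch}\operatorname{Ker}S_i=\frac{\sum_{l\ge0}(-1)^lq^{l(l+1)/2}}{\prod_{n\ge1}(1-q^n)^3}.$$
In degree $3$, each kernel has dimension $14$, while $F_{123}$ has dimension $22$.

We have $[A^1_1,A^2_{-1}]=1$, so the two operators $\eta_0$ anticommute. Their product vanishes on both kernels. In degree $3$ it is the linear functional
$$\operatorname{Res}_\zeta\operatorname{Res}_{\omega}\,(\zeta-\omega)\exp\Bigl(-\sum_{n>0}\frac{A^1_n\zeta^{-n}+A^2_n\omega^{-n}}n\Bigr).$$
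This functional is nonzero, since its quadratic part is $\frac12(A^1_2A^2_1-A^1_1A^2_2)$.

So $K_{123}$ has dimension at least $14+14-21=7$ in degree $3$. There are only six plane partitions of $3$, and the conjecture fails for this word.

### 5.2 Words with turns of both signs

**Proposition 5.** *If $\kappa=abc^nba$ with $n\ge1$, then $K_\kappa=Y_\kappa$.*

*Proof.* Here $N=(2,2,n)$. Put $\kappa'=bc^nba$, with origin $(1,0,0)$, and let $Z=K_{\kappa'}/Y_{\kappa'}$. By Proposition 3, $K_\kappa/Y_\kappa$ embeds in $F_1\otimes Z$. Suppose that $K_\kappa/Y_\kappa\ne0$.

We first describe $Z$ in low degrees. By Corollary 1 for the reversed word $abc^nb$, the module $Z$ has a single singular vector $s$ up to a scalar, and its degree is $2n+3$.

By Proposition 4, we may compute the weights of $Z$ from the word $c^nbba$. Its three runs of equal letters occupy the following regions in $x\ge1$:
$$z<n;\qquad z\ge n,\ y<2;\qquad z\ge n,\ y\ge2,\ x=1 .$$
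By Theorem 3, a configuration occurring in $\operatorname{gr}K_{c^nbba}$ is a plane partition on the first two regions together, and also on the last two together. If it is not a plane partition, it meets the third region. It then contains
$$\tau_0=\{(1,y,z):0\le y\le1,\ 0\le z\le n\}\cup\{(1,2,n)\},$$
which has $2n+3$ boxes. Thus $s$ spans the degree $2n+3$ part of $Z$ and has the weight of $\tau_0$. Every weight of $Z$ in degree $2n+4$ is obtained by adding to $\tau_0$ one of the boxes
$$(2,0,0),\qquad(1,2,0),\qquad(1,0,n+1),\qquad(1,3,n).\tag{5.1}$$
By (2.3), the eigenvalue $\psi_s(u)$ of $\psi(u)$ on $s$ has denominator $\prod(u-h(p))$ over the boxes (5.1). Its numerator is the same product over
$$(2,2,0),\qquad(2,0,n+1),\qquad(0,2,n),\qquad(1,2,n-1).\tag{5.2}$$

Now take a singular eigenvector of $F_1\otimes Z$. By Lemma 1, its $D_1$-leading component is a multiple of some $\lambda\otimes s$. For a removable box $p$ of $\lambda$, the next component of the equation defining a singular vector reads
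$$\beta\,\frac{\psi_s(u)}{u-h(p)}\,s+f(u)v'=0,$$
with $\beta\ne0$ and $v'\in Z$ of degree $2n+4$.

If $Hs=Es$, then (2.1) gives $f(u)v'=f_0(u+E-H)^{-1}v'$. This has poles only at the diagonals (5.1). So $p$ lies on one of the diagonals (5.1) or (5.2). Since $p\in\Lambda_1$, it is one of
$$(0,1,n-2),\qquad(0,2,n-1),\qquad(0,2,n).$$
These boxes are totally ordered, so $\lambda$ has at most one removable box. Hence $\lambda$ is empty, or is a rectangle of size $2\times(n-1)$, $3\times n$ or $3\times(n+1)$. In particular, $\lambda$ is determined by the degree of the singular vector.

Consider the lowest degree part of $K_\kappa/Y_\kappa$. All $J_m$ with $m>0$ vanish on it. By (2.4), $W$ has there the single eigenvalue
$$\sum_{p\in\lambda\cup\tau_0}\bigl(h(p)-\tfrac12h(N)\bigr).$$
Since $\kappa$ is a palindrome, $\rho$ acts on this space. By (4.1), the eigenvalue is zero.

As $N_a=N_b$ and $h_1/h_2$ is irrational, it follows that $\sum(x-y)=0$, the sum being taken over $\lambda\cup\tau_0$. The set $\tau_0$ contributes $n$. The four possible $\lambda$ contribute $0$, $-(n-1)$, $-3n$ and $-3(n+1)$. The total is never zero, which is a contradiction. ∎

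**Proposition 6.** *If $\kappa$ has turns of both signs, then $K_\kappa=Y_\kappa$.*

*Proof.* Choose two consecutive turns of opposite signs, and let the first be $ab^kc$. Let $w$ be the maximal word in $b$ and $c$ that follows this letter $a$. The next turn is the end of $wa$, so it is $bc^la$ or $cb^la$. The former has the same sign as $ab^kc$. Hence $w$ begins and ends with $b$.

Admissible interchanges transform the word $awa$ first into $ab^{j+1}c^nba$ and then into $b^jabc^nba$. Propositions 5, 3 and 4 give $K_{awa}=Y_{awa}$. This factor contains all three colours, so Proposition 3 extends the equality to $\kappa$ one letter at a time. ∎

### 5.3 Words with turns of one sign

**Proposition 7.** *If $\kappa$ has a turn and all its turns have the same sign, then $K_\kappa\ne Y_\kappa$.*

*Proof.* We first put $\kappa$ in a normal form. Relabel the colours so that all turns are positive, and read colours modulo $3$.

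An adjacent pair $(d,d-1)$ has no neighbour of the third colour, since that would create a negative turn. So it may be interchanged. Consider the maximal factor in the colours $d,d-1$ containing the pair. The interchange does not alter an end letter of this factor that is adjacent to the third colour. Therefore all turns remain positive.

Each such step lowers the number of pairs $i<j$ with $\kappa_j=\kappa_i-1$. By Proposition 4, we may thus assume that $\kappa=B_1\cdots B_s$, where $s\ge3$, each $B_j$ is a run of equal letters, and any three consecutive runs have distinct colours.

Let the *slab* $\Sigma_j$ be the union of the layers of $B_j$. Put
$$V=Y_{B_1}\otimes\cdots\otimes Y_{B_s},\qquad U_j=Y_{B_1}\otimes\cdots\otimes Y_{B_jB_{j+1}}\otimes\cdots\otimes Y_{B_s}\subset V.$$
Then $K_\kappa=\bigcap_jU_j$. The space $\operatorname{gr}V$ is spanned by the configurations that are plane partitions on each slab, and we consider only these. Call one *stable at $j$* if it is a plane partition on $\Sigma_j\cup\Sigma_{j+1}$. The configurations stable at $j$ span $\operatorname{gr}U_j$.

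Write $B_1=a^k$, and let $b$ be the colour of $B_2$. Let $\tau$ consist of all boxes of the layers with coordinates at most $2r$, together with the box $(k,2r+1,0)\in\Sigma_3$. It is stable at every $j$. It is not a plane partition, because it lacks $(k-1,2r+1,0)$. Let $\mu$ be its weight.

If a box $p\ge0$ has all coordinates less than $r$, then $\tau$ contains every box of the layers on the diagonal of $p$. So does every configuration of weight $\mu$. Any such configuration therefore satisfies the height hypothesis of Lemma 2(ii) on any three consecutive slabs.

We claim that, in weight $\mu$,
$$\operatorname{gr}(U_i\cap U_j)=\operatorname{gr}U_i\cap\operatorname{gr}U_j .$$
For $|i-j|\ge2$ this is clear, since the two conditions involve different tensor factors.

Let $\tau'$ have weight $\mu$ and be stable at $j$ and $j+1$. Let $\nu$ be the weight of its part in $\Sigma_j\cup\Sigma_{j+1}\cup\Sigma_{j+2}$. By Lemma 2(ii), the whole $\nu$-weight space of $Y_{B_j}\otimes Y_{B_{j+1}}\otimes Y_{B_{j+2}}$ lies in
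$$(Y_{B_jB_{j+1}}\otimes Y_{B_{j+2}})\cap(Y_{B_j}\otimes Y_{B_{j+1}B_{j+2}}).$$
Tensoring with the other factors gives $\tau'\in\operatorname{gr}(U_j\cap U_{j+1})$, which proves the claim.

By Lemma 3 of appendix C, applied to $V_\mu$, the dimension of $(K_\kappa)_\mu$ is the number of configurations of weight $\mu$ that are stable at every $j$. These include all plane partitions of weight $\mu$ with pit $N$, and also $\tau$. Hence $\dim(K_\kappa)_\mu>\dim(Y_\kappa)_\mu$. ∎

### 5.4 The criterion and the missing operator

Theorems 2 and 3 and Propositions 6 and 7 give our main result.

**Theorem 4.** *Let $h_1/h_2\notin\mathbb Q$. The following are equivalent:*

*(i) the joint kernel $K_\kappa$ is the corner algebra $Y_\kappa$;*

*(ii) $\operatorname{ch}K_\kappa=\sum_\pi q^{|\pi|}$, summed over the plane partitions with pit $N$;*

*(iii) $\kappa$ uses at most two colours, or has turns of both signs.*

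**Corollary 2.** *If $N_1N_2N_3\ne0$, the conjecture fails for the ordering $1^{N_1}2^{N_2}3^{N_3}$. For any $N$, it holds for some ordering if and only if $N$ is not a permutation of $(k,1,1)$ with $k\ge1$. In particular, the character of the joint kernel can depend on the ordering.*

*Proof.* The standard ordering has exactly one turn. By the proof of Proposition 6, turns of both signs require two colours that each occur at least twice. Conversely, if all colours occur and $N_a,N_b\ge2$, we may begin the word with $abcba$. ∎

Finally, let $ab^kc$ be any turn of $\kappa$, with $a$ in position $i$. By Theorem 3, the map $\theta:Y_{b^kc}\to Y_{cb^k}$ can be applied to vectors of $K_\kappa$ in the next $k+1$ positions. It makes the letters $a$ and $c$ adjacent. Define $\bar S$ on $K_\kappa$ to be this map followed by the fermionic screening operator of the new pair $ac$.

**Theorem 5.** *For every word $\kappa$ and every choice of a turn, $Y_\kappa=K_\kappa\cap\operatorname{Ker}\bar S$.*

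*Proof.* The right side is a submodule containing the vacuum.

Suppose first that $\kappa=ab^kc$. Inside $F_1\otimes M[\epsilon_a,N]$, the right side is $K_{ab^kc}\cap K_{acb^k}$. By Corollary 1 for these two words, a singular eigenvector of its quotient by $Y_\kappa$ would be of type (b) and also of type (c). So the quotient is zero.

For general $\kappa$, the right side is therefore contained in $\cdots\otimes Y_{ab^kc}\otimes\cdots$. This factor contains all three colours, and Proposition 3 extends it to the whole word. ∎

## Appendix A

We verify Proposition 1. By Theorem 1(i), it suffices to take $r=2$. Let $g=g_1+g_2$, and let $\nu=(g_1^{-1}+g_2^{-1})/h_c^2$ be the level of $A=A^1$. Both numbers are nonzero. The bosons $J$ and $A$ commute, and
$$\frac{J^1}{g_1}=\frac{J+h_cg_2A}g,\qquad\frac{J^2}{g_2}=\frac{J-h_cg_1A}g .$$
Substitution in (2.4) and (2.5) gives
$$H=H_J+\frac1g\sum_{n\ne0}J_{-n}L_n+\gamma L_0+\gamma'\sum_{l+m+n=0}:\!A_lA_mA_n\!:\,,$$
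where
$$L_n=\frac1{2\nu}\sum_m:\!A_mA_{n-m}\!:+\frac{\sigma h_cg_1g_2}2(n+1)A_n .$$
Here $A_0=0$ on $F_\kappa$, the operator $H_J$ involves only the $J_n$, and $\gamma,\gamma'$ are constants with $\gamma'=0$ when $\kappa_1=\kappa_2$.

With respect to the Virasoro generators $L_n$, the screening current has conformal weight
$$\frac\nu2-\frac{h_{\kappa_1}+h_{\kappa_2}}{2h_c}=1 .$$
So the $L_n$, like the $J_n$, preserve $\operatorname{Ker}S_1$. When $\kappa_1\ne\kappa_2$, we have $\nu=1$. The boson–fermion correspondence then writes the cubic term as $\sum_nc_n:\!\xi_{-n}\eta_n\!:$. Its commutator with $\eta_0$ is a multiple of $\eta_0$, so it also preserves the kernel.

## Appendix B

We describe a set $\tau$ of boxes by its height function $\tau(x,y)$. The boxes of $\tau$ over the cell $(x,y)$ are those with $0\le z<\tau(x,y)$.

**Lemma 2.**

*(i) Consider sets that are plane partitions on each of the regions $\Sigma_1=\{x<k\}$ and $\Sigma_2=\{x\ge k\}$ of $\mathbb Z_{\ge0}^3$. If $\tau$ is a plane partition, no other such set has the same weight.*

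*(ii) Consider sets that are plane partitions on each of the regions*
$$\Sigma_1=\{x<k\},\qquad\Sigma_2=\{x\ge k,\ y<l\},\qquad\Sigma_3=\{x\ge k,\ y\ge l,\ z<m\}.$$
*Suppose that $\tau$ is a plane partition on $\Sigma_1\cup\Sigma_2$ and on $\Sigma_2\cup\Sigma_3$, and that $\tau(k-1,l-1)\ge m$. Then every such set $\tau'$ of the same weight is a plane partition on $\Sigma_1\cup\Sigma_2$ and on $\Sigma_2\cup\Sigma_3$.*

*Proof.* Call $\tau(x,y)-y$ the *entry* of $\tau$ at $(x,y)$. Let $n(d,j)$ count the boxes with $x-y=d$ and $z-y=j$. Then $n(d,j-1)-n(d,j)$ is the number of cells on the line $x-y=d$ with entry $j$, minus the number of cells on that line with $y=-j$.

So the weight determines the multiset of entries on each line $d$. Within one region, the entries decrease strictly along a line. It remains to see how they are distributed among the regions.

Let $\tau'$ have the same weight as $\tau$. We show by descending induction on $d$ that $\tau'=\tau$ on $\Sigma_2$. For large $d$ both height functions vanish.

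Suppose that the line $d$ meets both $\Sigma_1$ and $\Sigma_2$, and put $y_0=k-d\ge1$. Every entry of $\tau'$ in $\Sigma_2$ on this line is at most
$$\tau'(k,y_0)-y_0\le\tau'(k,y_0-1)-y_0=\tau(k,y_0-1)-y_0<\tau(k-1,y_0-1)-(y_0-1).$$
The last number is the smallest entry of $\tau$ in $\Sigma_1$ on this line. So no entry of $\tau$ in $\Sigma_1$ can move to $\Sigma_2$. This completes the induction in case (i), and it also gives $\tau'=\tau$ on $\Sigma_1$.

In case (ii), every entry of $\tau'$ in $\Sigma_2$ on a line $d>k-l$ is at least
$$\tau'(d+l-1,l-1)-l+1\ge\tau'(d+l,l-1)-l+1=\tau(d+l,l-1)-l+1>\tau(d+l,l)-l .$$
The last number is the largest entry of $\tau$ in $\Sigma_3$ on this line. So no entry of $\tau$ in $\Sigma_3$ can move to $\Sigma_2$ either, and the induction is complete.

Now let $d\ge k-l$. On this line, the entries of $\tau$ in $\Sigma_1$ are at least $m-l+1$, while those of $\tau'$ in $\Sigma_3$ are at most $m-l$. So $\tau'=\tau$ on all these lines.

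The required inequalities are $\tau'(k-1,y)\ge\tau'(k,y)$ for $y<l$, and $\tau'(x,l-1)\ge\tau'(x,l)$ for $x\ge k$. They involve only cells on these lines, so they hold. ∎

## Appendix C

The following is a linear form of the diamond lemma [Be].

**Lemma 3.** *Let $E$ be a finite-dimensional filtered vector space, and fix a homogeneous basis of $\operatorname{gr}E$. Let $U_j$ be subspaces such that each $\operatorname{gr}U_j$ is spanned by basis vectors. If $\operatorname{gr}(U_i\cap U_j)=\operatorname{gr}U_i\cap\operatorname{gr}U_j$ for all $i,j$, then*
$$\operatorname{gr}\Bigl(\bigcap_jU_j\Bigr)=\bigcap_j\operatorname{gr}U_j .$$

*Proof.* Give $E^*$ the dual filtration, and let $I_j$ be the annihilator of $U_j$. Counting dimensions, the hypothesis gives $\operatorname{gr}(U_i+U_j)=\operatorname{gr}U_i+\operatorname{gr}U_j$. Hence $\operatorname{gr}(I_i\cap I_j)=\operatorname{gr}I_i\cap\operatorname{gr}I_j$.

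For each dual basis vector $\tau$ in $\sum_j\operatorname{gr}I_j$, choose an index $j(\tau)$ and an element $v_\tau\in I_{j(\tau)}$ with leading component $\tau$. We show by induction along the filtration that every $I_i$ lies in the span of the $v_\tau$.

It suffices to consider $v\in I_i$ whose leading component is a dual basis vector $\tau$. There is $v'\in I_i\cap I_{j(\tau)}$ with the same leading component. Then $v-v'\in I_i$ and $v'-v_\tau\in I_{j(\tau)}$ lie in an earlier step of the filtration, so the induction hypothesis applies to both.

Thus $\dim\sum_jI_j\le\dim\sum_j\operatorname{gr}I_j$. Equivalently, $\dim\bigcap_jU_j\ge\dim\bigcap_j\operatorname{gr}U_j$. Since $\operatorname{gr}\bigl(\bigcap_jU_j\bigr)\subset\bigcap_j\operatorname{gr}U_j$, the lemma follows. ∎
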